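\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\occ}{\operatorname{occ}}

\begin{document}

\title{Delocalization at zero energy for the topologically trivial chiral block band matrices in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the chiral block band matrices on the two-dimensional torus of side $L$. Their off-diagonal part consists of independent $W\times W$ complex Gaussian blocks with variance $\alpha^{|x-y|}$. This is the sublattice version of Wegner's orbital model, and it is topologically trivial. Gade and Wegner predicted in 1991 that such models escape localization at zero energy. We prove this for every $\alpha\in(0,1)$ and every fixed $W\ge W_0(\alpha)$, uniformly in $L$. With high probability the zero energy Green's function is as large somewhere far from its source as at the source. Its locally averaged moments decay no faster than a small power of the distance, and exponential dynamical localization fails in every interval around zero. For small $\alpha$ the Green's function decays exponentially, so the model has an Anderson transition. The proof combines a supersymmetric representation with a multiscale argument of Kosterlitz--Thouless type.
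\end{abstract}

\section{Introduction}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$, $L\ge3$, with the graph distance $|x-y|$. Place $W$ orbitals of each of two kinds at every site, and put $N=WL^2$. The site of an orbital $j$ is denoted by $[j]$. Let $X$ be the $N\times N$ matrix whose rows and columns are labelled by the orbitals of the first and of the second kind. Its entries are independent centered circular complex Gaussian variables with
\begin{equation}\label{J}
\EE|X_{ij}|^2=J_{[i][j]},\qquad J_{xy}=\alpha^{|x-y|},\qquad 0<\alpha<1 .
\end{equation}
The object of this paper is the Hermitian matrix
\begin{equation}\label{H}
H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}.
\end{equation}
It is the chiral unitary (class AIII) version of Wegner's $W$-orbital model \cite{We}, and its law is invariant under independent unitary rotations of the orbitals of each kind at each site. The Green's function of $H$ at zero energy has the blocks $G=X^{-1}$ and $G^*$.

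In two dimensions a generic random operator with short range hopping is expected to be localized at any strength of the disorder. Gade and Wegner \cite{GW,Ga} found that the center of the band of a chiral model should be an exception. In their sigma model the conductance is not renormalized at any order of perturbation theory, so a model with many orbitals should stay critical on all scales. For strongly dimerized couplings the model is an insulator \cite{MDH}, and the transition is believed to be driven by vortices \cite{KOPM}.

To our knowledge this prediction has not been proved. For the ordinary band matrices the one-dimensional picture is now well understood \cite{YY,Dr}. In two dimensions, delocalization was proved in \cite{DYYY} when the band width $W$ is a power of $N$, and in \cite{LY} when $W\ge(\log N)^{1+\varepsilon}$. Thus the volume is bounded in terms of $W$, as it should be in the unitary class. A recent preprint \cite{OA} asserts that the two-dimensional Anderson model has pure point spectrum at every disorder. The published proofs of delocalization in the plane that we know of rely on a topological invariant \cite{GKS,PRR}. In the chiral class the analogous invariants are the weak winding numbers, studied in the physics literature in \cite{XK,ZX}; see \cite{MS} for rigorous results in one dimension. They are of no help for (\ref{J}) -- (\ref{H}). The law of $X$ is invariant under transposition, so the mean winding numbers vanish for all $\alpha$ and $W$, including those for which the model is localized.

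To state the results, fix a row $i_x$ at each site $x$ and set
\begin{equation}\label{I}
I_x(y)=\sum_jJ_{y[j]}\,|G_{j\,i_x}|^2 .
\end{equation}
This is the intensity near $y$ of the Green's function with the source at $x$. If the row $i_x$ is deleted, the remaining matrix has almost surely a one-dimensional kernel, spanned by a unit vector $\psi$. It is the zero mode created by a vacancy at $x$. We write $\PP_x$ for the law of $\{|\psi_j|\}$.

\begin{theorem}\label{thm:1}
Let $\alpha,\delta,\eta\in(0,1)$. There are $W_0$, $R_0$ and $c>0$, depending only on $\alpha,\delta,\eta$, such that the following holds for every $W\ge W_0$.
\begin{enumerate}
\item[(i)] For all $L$ and $x\ne y$,
\[
\PP\{I_x(y)\ge1\}\ge c\,|x-y|^{-\eta}.
\]
\item[(ii)] For $R_0\le R\le L/2$,
\[
\PP\Big\{\max_{R^{1-\eta}\le|y-x|\le R}I_x(y)\ge I_x(x)\Big\}\ge1-\delta .
\]
\item[(iii)] For $L\ge R_0$,
\[
\PP_x\Big\{\sum_{j:\,|[j]-x|\le L^{1-\eta}}|\psi_j|^2\ge\delta\Big\}\le\delta .
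\]
\item[(iv)] Let $(E_k,\varphi_k)$ be the normalized eigenpairs of $H$. There are no $\varepsilon,\gamma,C>0$ such that, for all $L$ and all orbitals $u,v$,
\begin{equation}\label{DL}
\EE\sum_{|E_k|\le\varepsilon}|\varphi_k(u)\varphi_k(v)|\le C\exp\{-|[u]-[v]|^\gamma\}.
\end{equation}
\end{enumerate}
\end{theorem}

All four statements follow from the fact that the zero mode hardly remembers the position of the vacancy.

\begin{theorem}\label{thm:2}
Let $\alpha,\delta,\eta\in(0,1)$. There is $W_0$ such that for all $W\ge W_0$, all $L$, all $x\ne y$ and every event $A$ determined by $\{|\psi_j|\}$,
\begin{equation}\label{main}
\PP_y(A)\ge\frac\delta4\,|x-y|^{-\eta}\,\big(\PP_x(A)-\delta\big).
\end{equation}
\end{theorem}

\noindent\textit{Remarks.}
\begin{enumerate}
\item \textit{If $W$ is fixed and $\alpha$ is small, then $G$ decays exponentially (Proposition \ref{p:loc}). Hence for each $W\ge W_0(1/2)$ both regimes occur as $\alpha$ varies.}
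\item \textit{By (i), $\sum_jJ_{y[j]}^{s/2}\,\EE|G_{ji_x}|^s\ge c|x-y|^{-\eta}$ for $0<s\le2$. So the fractional moment bound of \cite{AM} fails.}
\item \textit{The proof of Theorem \ref{thm:2} uses only that $J_{x'z}\ge\alpha J_{xz}>0$ for adjacent $x,x'$. It therefore applies also to $J=(1-\kappa\Delta)^{-1}$. It does not cover hopping of strictly finite range. We also do not address the value of the conductivity or the singularity of the density of states predicted in \cite{Ga,MDH}.}
\end{enumerate}

Our starting point is the approach of T.~Shcherbina \cite{Sh} to the block band matrices with finitely many blocks. There one writes a ratio of determinants as an integral over commuting and Grassmann variables, averages it, and keeps only the gauge invariant variables. The contributions that are hard to compute are then controlled by the identity which says that the superintegral equals one. We use the same scheme. At zero energy the Grassmann integral of the chiral model turns out to be positive, and the normalization identity holds for every distribution of the rows among the sites. This family of identities replaces the steepest descent analysis, and so the number of blocks may be arbitrary. Positivity and Ward identities were combined earlier for the hyperbolic sigma model in three dimensions \cite{DSZ}.

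The representation reduces Theorem \ref{thm:2} to a lower bound on the two-point function of a model of integer currents, similar to the dual of the plane rotator. Such bounds go back to Fr\"ohlich and Spencer \cite{FS}; see \cite{GS,DG} for disordered versions. We could not apply these results, because our currents are bounded and live in a correlated random environment, so we give a self-contained argument. It borrows dithered rounding from signal processing \cite{Sc}, the slowly varying shifts of the Mermin--Wagner theorem in the form of \cite{Pf}, and G\'acs's decomposition of a sparse set into islands (see \cite{DRS}).

Section 2 derives the integral representation and the Ward identities. Section 3 introduces continuous variables and the elementary step of the multiscale argument. The theorems are proved in Section 4, and the Appendix treats small $\alpha$.

\subsection{Notation}
\begin{itemize}
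\item $C,c$ are positive constants. In Sections 3, 4.1 and 4.2 they are absolute.
\item \emph{Bonds} are the edges of $\Lambda$. A bond $e=(e^-,e^+)$ is oriented in the positive coordinate direction. A \emph{current} is a real function on the bonds, and
\[
(\dv m)_x=\sum_{e^+=x}m_e-\sum_{e^-=x}m_e .
\]
\item For a function $b$ on the faces of $\Lambda$, $(\partial b)_e$ is its value to the left of $e$ minus its value to the right of $e$. Thus $\dv\partial b=0$.
\item Bonds and faces are identified with their centers in $\mathbb T=(\mathbb R/L\mathbb Z)^2$, and $\dist$ is the Euclidean distance on $\mathbb T$.
\item A \emph{profile} is a vector $n\in\mathbb Z_{\ge0}^\Lambda$ with $\sum n_x=N-1$. We put $n!=\prod n_x!$ and $n^x=W-\delta_x$.
\end{itemize}

\section{Integral representation}

For a profile $n$, let $X^n$ be the $(N-1)\times N$ Gaussian matrix with $n_x$ independent rows of type $x$ for each $x$. A row of type $x$ has independent entries with variances $J_{x[j]}$. Let $\psi$ span the kernel of $X^n$, and put
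\[
t_j=\log|\psi_j/\psi_1|^2,\qquad S_x=\sum_jJ_{x[j]}e^{t_j},\qquad p_{xj}=J_{x[j]}e^{t_j}/S_x .
\]
For $n=n^x$ the law of $t$ is equivalent to $\PP_x$, in the sense that $t$ and $\{|\psi_j|\}$ determine each other. For a pair of columns $\tau=\{j,k\}$ set $w_\tau(x)=p_{xj}p_{xk}$. By (\ref{J}),
\begin{equation}\label{Har}
w_\tau(x')\ge\alpha^4w_\tau(x)\qquad\text{if }|x-x'|=1,
\end{equation}
whatever $t$ is.

\begin{proposition}\label{p:tree}
The vector $(t_2,\dots,t_N)$ has the density
\begin{equation}\label{tree}
n!\sum_T\sum_{s}\prod_{\tau\in T}w_\tau(s(\tau)).
\end{equation}
Here $T$ runs over the spanning trees of the complete graph on the columns, and $s$ runs over the maps from the edges of $T$ to $\Lambda$ with $|s^{-1}(x)|=n_x$ for all $x$.
\end{proposition}

\begin{proof}
Normalize $\psi_1=1$, and let $X'$ be $X^n$ without its first column. Given $X'$, the vector $(\psi_2,\dots,\psi_N)$ is the image of the first column under $-X'^{-1}$. Hence its density at $(\phi_2,\dots,\phi_N)$ is
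\begin{equation}\label{KR}
\prod_i\frac1{\pi S_{x_i}}\cdot\EE\big\{|\det X'|^2\,\big|\,X^n\phi=0\big\}.
\end{equation}
Here $\phi_1=1$, $t_j=\log|\phi_j|^2$, $x_i$ is the type of the row $i$, and the first factor is the density of $X^n\phi$ at zero. (This is the Kac--Rice formula, cf.\ \cite{EK}.)

Put $V_{ij}=X^n_{ij}\phi_j$. Let $\chi_j,\bar\chi_j$, $j\ge2$, be Grassmann variables, let $\chi_1=\bar\chi_1=0$, and let $\int$ extract the coefficient of $\prod_{j\ge2}\chi_j\bar\chi_j$. Then
\[
|\det X'|^2\prod_j|\phi_j|^2=\int\prod_i\Big(\sum_jV_{ij}\chi_j\Big)\Big(\sum_k\bar V_{ik}\bar\chi_k\Big).
\]
The factors are even, and they remain independent under the conditioning. Given $\sum_jV_{ij}=0$, a row of type $x$ has the covariance $S_x(p_{xj}\delta_{jk}-p_{xj}p_{xk})$. So the conditional mean of its factor is
\[
S_x\sum_{j<k}p_{xj}p_{xk}(\chi_j-\chi_k)(\bar\chi_j-\bar\chi_k).
\]
Expand the product by choosing one pair $\{j,k\}$ for every row. The Grassmann integral is then the squared determinant of the reduced incidence matrix of the chosen pairs. It equals $1$ if they form a spanning tree, and $0$ otherwise.

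The factors $S_x$ cancel those in (\ref{KR}). Moreover, $d^2\phi_j/(\pi|\phi_j|^2)=dt_j\,d\arg\phi_j/2\pi$, and nothing depends on the phases. Finally, given $T$ and $s$, there are $n!$ ways to assign the rows to the edges.
\end{proof}

We regard the terms of (\ref{tree}) as a probability law of $(t,T,s)$, and think of the edge $\tau$ as a particle at the site $s(\tau)$. Independently for each particle, if $s(\tau)=x$, declare it \emph{mobile on the bond} $\{x,x'\}$ with probability
\begin{equation}\label{mob}
\tfrac14\min\{1,\,w_\tau(x')/w_\tau(x)\}\ge\alpha^4/4
\end{equation}
for each of the four neighbors $x'$. With the remaining probability it is immobile.

The \emph{environment} $\cE$ consists of $t$, $T$, the bonds of the mobile particles and the sites of the immobile ones. Let $K_e$ be the number of particles mobile on $e$, and let $m_e$ be the number of those that sit at $e^+$. The numbers of particles at the sites are given by $\kappa+\dv m$, where $\kappa$ is determined by $\cE$. Let $\pi_e$ be the binomial law with parameters $(K_e,1/2)$, and set
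\[
\QQ_\cE=\prod_e\pi_e,\qquad \cZ(n)=\QQ_\cE\{\kappa+\dv m=n\}.
\]
From now on $\PP_x$ and $\EE_x$ refer to this extended space, with $n=n^x$.

\begin{proposition}\label{p:ward}
Under $\PP_x$, given $\cE$, the current $m$ has the law $\QQ_\cE$ conditioned on $\kappa+\dv m=n^x$. For any $q\in\mathbb Z^\Lambda$ with zero sum, any $y$, and any event $A$ determined by $t$,
\begin{gather}
\EE_x\{\cZ(n^x+q)/\cZ(n^x)\}\le1,\label{ward}\\
\PP_y(A)\ge\EE_x\{\mathbf 1_A\,\cZ(n^y)/\cZ(n^x)\}.\label{xy}
\end{gather}
For any integer current $k$,
\begin{equation}\label{shift}
\EE_x\Big\{\prod_e\frac{\pi_e(m_e+k_e)}{\pi_e(m_e)}\,\Big|\,\cE\Big\}\le\frac{\cZ(n^x+\dv k)}{\cZ(n^x)} .
\end{equation}
\end{proposition}

\begin{proof}
A particle mobile on $\{x,x'\}$ has the weight $\frac14\min\{w_\tau(x),w_\tau(x')\}$ at both ends of the bond. So for every profile $n$ the law of $(\cE,m)$ is
\[
n!\,\mu(d\cE)\,\QQ_\cE(m)\,\mathbf 1\{\kappa+\dv m=n\},
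\]
with a measure $\mu$ that does not depend on $n$. This gives the first assertion and (\ref{shift}). It also gives (\ref{xy}), since $n^x!=n^y!$.

The total mass is one, that is,
\[
\int\cZ(n)\,d\mu=1/n!\qquad\text{for every profile }n.
\]
If $n^x+q$ has a negative entry, then $\cZ(n^x+q)=0$. Otherwise the left side of (\ref{ward}) is at most $n^x!/(n^x+q)!$. This ratio is at most $\prod_zW^{-q_z}=1$, because $a!/(a+q_z)!\le W^{-q_z}$ for $a\in\{W-1,W\}$.
\end{proof}

\section{Preliminary results}

In this section $x$ is fixed, and $\PP$ stands for $\PP_x$ together with all the auxiliary randomness.

\subsection{Flatness of the weights}

Given an integer $M\ge1$ and $\varepsilon\in(0,1)$, call a bond \emph{rough} if
\[
\min_{|j|\le M}\pi_e(m_e+j)<(1-\varepsilon)\pi_e(m_e).
\]

\begin{lemma}\label{l:flat}
If $W\ge W_0(\alpha,M,\varepsilon)$, then for every set of bonds $B$ the probability that all bonds of $B$ are rough is at most $\varepsilon^{|B|}$.
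\end{lemma}

\begin{proof}
We have $\pi_e(m+1)/\pi_e(m)=(K_e-m)/(m+1)$. Hence there are $\gamma\in(0,1)$ and $K_0$ such that $e$ is not rough if $K_e>K_0$ and $|2m_e-K_e|\le\gamma K_e$. Fix an integer $k$, and increase $K_0$ so that $K_0\ge4k/\gamma$. Call $e$ \emph{poor} if $K_e\le K_0$. If it is not poor, call it \emph{low} if $2m_e<(1-\gamma)K_e$, and \emph{high} if $2m_e>(1+\gamma)K_e$. Every rough bond is of one of these three types.

For a low bond,
\[
\frac{\pi_e(m_e+k)}{\pi_e(m_e)}\ge\Big(\frac{K_e-m_e-k}{m_e+k}\Big)^k\ge(1+\gamma)^k .
\]
For a high bond the same holds with $m_e-k$ in place of $m_e+k$. Apply (\ref{shift}), (\ref{ward}) and Markov's inequality to the current $k\mathbf 1_{B_1}-k\mathbf 1_{B_2}$. We find that, for disjoint sets $B_1,B_2$, all bonds of $B_1$ are low and all bonds of $B_2$ are high with probability at most $(1+\gamma)^{-k(|B_1|+|B_2|)}$.

At least $2(W-1)\ge W$ particles sit at the ends of each bond. By (\ref{mob}) and the independence of the choices,
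\[
\EE\exp\Big\{-\sum_{e\in B_3}K_e\Big\}\le\exp\{-\alpha^4W|B_3|/8\}.
\]
So all bonds of $B_3$ are poor with probability at most $e^{(K_0-\alpha^4W/8)|B_3|}$.

There are $3^{|B|}$ ways to split $B$ into $B_1,B_2,B_3$, and in each of them $B_1\cup B_2$ or $B_3$ contains at least half of $B$. It remains to take $k$ large and then $W$ large.
\end{proof}

\subsection{Continuous variables}

Let $\sigma$ be a large integer, and let $\zeta$ be the probability density on $(-\sigma,\sigma)$ proportional to $\exp\{-1/(1-z^2/\sigma^2)\}$. Independently of $(\cE,m)$, take i.i.d.\ variables $\xi_e$ with the density $\zeta$ on the bonds, and i.i.d.\ variables $U_v$, uniform in $[0,1)$, on the faces. Put $d_e=1-|\xi_e|/\sigma$. The law of $d_e$ does not depend on $\sigma$, and $d_e^{-1}$ has all moments. Direct differentiation gives
\begin{equation}\label{curv}
|(\log\zeta)''(\xi_e+z)|\le C\sigma^{-2}d_e^{-3}\qquad\text{for }|z|\le\sigma d_e/2 .
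\end{equation}
Write $Y=(\xi,U)$, and define the integer currents
\[
\nu_e(Y)=\lfloor\xi_e+(\partial U)_e\rfloor,\qquad O=m-\nu(Y).
\]
Note that $|\nu_e|\le\sigma+1$. We use $(O,Y)$ as coordinates instead of $(m,Y)$. The numbers of particles at the sites become
\[
\occ(Y)=\kappa+\dv(O+\nu(Y)).
\]

A \emph{move} is a pair $g=(f,\omega)$, where $f$ is a current, $\omega$ is an $\mathbb R/\mathbb Z$-valued function on the faces, and $f+\partial\omega=0$ modulo $1$. It acts by
\[
gY=(\xi+f,\ U+\omega\bmod1),
\]
and leaves $\cE$ and $O$ unchanged. Moves commute and preserve the Lebesgue measure. If $U'$ is the new value of $U$, then $f+\partial(U'-U)$ is an integer current, and it equals $\nu(gY)-\nu(Y)$. Therefore
\begin{equation}\label{occ}
\occ(gY)=\occ(Y)+\dv f .
\end{equation}
For a real function $b$ on the faces we put $g_b=(-\partial b,\,b\bmod1)$. Such a move preserves $\occ$.

We shall run a random procedure which changes $Y$, preserves $\cE$, $O$ and $\occ(Y)$, and keeps a discrete record $h$. The record determines a set $\Phi$ of \emph{frozen} bonds and a subset $\cA\subset\Phi$ of \emph{active} bonds. A move is \emph{admissible} if $f=0$ on $\Phi$ and $\omega=0$ on the faces adjacent to $\cA$. The same procedure can be started with $m$ distributed according to $\QQ_\cE$, and we keep the symbol $\QQ_\cE$ for the resulting law. Since $\occ$ is preserved, at every step $\PP(\,\cdot\,|\,\cE)$ is $\QQ_\cE$ conditioned on $\occ=n^x$. The following property will be maintained.

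\medskip\noindent
\textbf{(I)} \textit{Under $\QQ_\cE$ the joint density of $(O,h,Y)$ has the form
\[
F(Y)\prod_{e\notin\Phi}\zeta(\xi_e),
\]
where $F=F_{\cE,O,h}$ is invariant under the admissible moves. For $e\notin\Phi$ the variable $\xi_e$ has its initial value.}
\medskip

The procedure starts as follows. Put $\underline\pi_e=\min_{|j|\le\sigma+1}\pi_e(O_e+j)$. Independently for each bond, declare $e$ active with probability $1-\underline\pi_e/\pi_e(m_e)$. Record the set $\cA_0$ of active bonds, and put $\Phi=\cA=\cA_0$.

\begin{lemma}\label{l:start}
After this step (I) holds. If $W\ge W_0(\alpha,2\sigma+2,\varepsilon)$, then $\PP\{B\subset\cA_0\}\le(2\varepsilon)^{|B|}$ for every set of bonds $B$.
\end{lemma}

\begin{proof}
The density is
\[
\prod_{e\notin\cA_0}\zeta(\xi_e)\,\underline\pi_e\prod_{e\in\cA_0}\zeta(\xi_e)\big(\pi_e(O_e+\nu_e)-\underline\pi_e\big).
\]
An admissible move changes neither $\xi_e$ nor $\nu_e$ for $e\in\cA_0$, which gives (I). A bond that is not rough, with $M=2\sigma+2$, becomes active with conditional probability at most $\varepsilon$. Sum over the possible sets of rough bonds in $B$ and use Lemma \ref{l:flat}.
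\end{proof}

\subsection{Removing a group of active bonds}

Suppose that the record determines a bond $c$, a radius $r\ge4$, a set $\mathcal I\subset\cA$ of bonds within distance $r$ of $c$, and a real function $b$ on the faces. Let $D$ be the set of bonds within distance $3r$ of $c$. We assume that
\begin{enumerate}
\item[(a)] $|\partial b|\le2/r$, and $\partial b=0$ on $\Phi$ and outside $D$;
\item[(b)] $b=1$ on the faces adjacent to $\mathcal I$, and $b=0$ on the faces adjacent to $\cA\setminus\mathcal I$.
\end{enumerate}
Set
\[
\Gamma(Y)=\prod_{e\in D\setminus\Phi}\zeta(\xi_e),\qquad\Gamma_*(Y)=\min_{0\le\theta\le1}\Gamma(g_{-\theta b}Y).
\]
An \emph{attempt} is the following step. Draw $\Theta$ uniformly from $[0,1]$ and put $Y'=g_{\Theta b}Y$. With probability $\Gamma_*(Y')/\Gamma(Y)\le1$ the attempt is a \emph{success}: we replace $Y$ by $Y'$ and remove $\mathcal I$ from $\cA$. Otherwise $Y$ and $\cA$ are kept, and the attempt is a failure. A failure is \emph{tame} if
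\begin{equation}\label{tame}
\sum_{e\in D\setminus\Phi}d_e^{-3}\le C_0r^2,\qquad C_0=200\,\EE\,d_e^{-3},
\end{equation}
and \emph{wild} otherwise. In all cases we then add $D$ to $\Phi$ and record which of the three outcomes has occurred. The value of $\Theta$ is not recorded.

\begin{lemma}\label{l:att}
An attempt preserves (I). Let $Q\ge1$ be an integer, and let $\cF$ be generated by $\cE$, $O$ and the record before the attempt. If $\sigma\ge\sigma_0(Q)$, then
\[
\PP\{\text{tame failure}\mid\cF\}\le5/Q .
\]
\end{lemma}

\begin{proof}
An attempt changes $\xi$ only on $D\setminus\Phi$, and these bonds become frozen. A failure of either kind multiplies the density by a function of $\{\xi_e\}_{e\in D\setminus\Phi}$, so (I) persists.

After a success, by the change of variables $Y'=g_{\Theta b}Y$, the density becomes
\[
\Gamma_*(Y)\,\overline F(Y)\prod_{e\notin\Phi\cup D}\zeta(\xi_e),\qquad\overline F(Y)=\int_0^1F(g_{-\theta b}Y)\,d\theta .
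\]
By (a) and (b) the move $g_b$ is admissible. So the integrand has period $1$ in $\theta$, and $\overline F$ is invariant under $g_{sb}$ for all real $s$. Since moves commute, $\overline F$ is also invariant under the moves that were admissible before the attempt.

Now let $g=(f,\omega)$ be admissible after the attempt. As $f=0$ on $D$, the function $\omega$ takes one and the same value $s$ on all faces adjacent to $\mathcal I$. Then $g_{-sb}\,g$ was admissible before the attempt, so $\overline F$ is invariant under $g$. So is $\Gamma_*$, which depends only on $\{\xi_e\}_{e\in D}$. This proves (I).

For the second assertion put $u(s)=\log(\Gamma(g_{sb}Y)/\Gamma(Y))$. The moves $g_{\pm Qb}$ are admissible and preserve $\occ$. Hence, by (I), $e^{u(\pm Q)}$ is the ratio of the values at $g_{\pm Qb}Y$ and at $Y$ of the conditional density of $Y$ given $\cF$. Therefore
\begin{equation}\label{mass}
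\EE\{e^{u(\pm Q)}\mid\cF\}\le1 .
\end{equation}
Let $\mathcal T$ be the event (\ref{tame}). On $\mathcal T$ we have $d_e\ge(C_0r^2)^{-1/3}$ for $e\in D\setminus\Phi$. So $2Q/r\le\sigma d_e/2$ if $\sigma$ is large in terms of $Q$. By (a) and (\ref{curv}),
\[
|u''(s)|\le C\sigma^{-2}C_0\le Q^{-2}\qquad\text{for }|s|\le Q,
\]
again for large $\sigma$. Thus $u(\pm Q)\ge\pm Qu'(0)-1/2$ on $\mathcal T$, and (\ref{mass}) yields
\[
Q\,\EE\{|u'(0)|\mathbf 1_{\mathcal T}\mid\cF\}\le\EE\{e^{Q|u'(0)|}\mathbf 1_{\mathcal T}\mid\cF\}\le2e^{1/2}<4 .
\]
Given $Y$, the probability of a success is at least $\min_{|s|\le1}e^{u(s)}$. On $\mathcal T$ this is at least $1-|u'(0)|-Q^{-2}/2$, and the bound follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

\subsection{The multiscale procedure}

Introduce the scales
\[
\ell_{k+1}=\ell_k^{3/2},\qquad\beta_k=3\ell_k^{5/4},\qquad R_k=\ell_{k+1}/4,\qquad\varepsilon_k=4\beta_k/R_k=48\ell_k^{-1/4}.
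\]
The parameters are chosen in the following order. The integer $Q=5\cdot4^{4800}$ is absolute. Then $\ell_0$ is taken large in terms of $\delta$; in particular,
\begin{equation}\label{scales}
\prod_k(1-\varepsilon_k)^{-1}\le3/2,\qquad2\sum_{j<k}\beta_j\le\ell_k/2 .
\end{equation}
Next, $\sigma$ is taken large in terms of $Q,\delta,\eta$. Finally, $W$ is so large that Lemmas \ref{l:flat} and \ref{l:start} hold with $M=2\sigma+2$ and $\varepsilon=\ell_0^{-30}/2$.

Stage $k$ of the procedure is run only if $\ell_{k+1}\le\sqrt L$. Let $\cA_k$ be the active set at its beginning. A bond of $\cA_k$ is \emph{isolated} if no bond of $\cA_k$ lies at a distance in $(\ell_k,R_k]$ from it. Choose, by a fixed rule, a maximal family of isolated bonds at mutual distances greater than $\ell_k$. We call them the \emph{centers} of the stage. They are more than $R_k$ apart, and every isolated bond is within $\ell_k$ of a center.

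Define $\phi_k:\mathbb T\to\mathbb T$ as follows. It is the identity outside the discs of radius $R_k/2$ about the centers. In each of these discs it is radial: it sends the radii $[0,2\beta_k]$ to $0$, and maps $[2\beta_k,R_k/2]$ linearly onto $[0,R_k/2]$. It has Lipschitz constant at most $(1-\varepsilon_k)^{-1}$ and moves points by at most $2\beta_k$. Put
\[
\Psi_k=\phi_{k-1}\circ\dots\circ\phi_0,\qquad\Psi_0=\mathrm{id}.
\]
By (\ref{scales}), $\Psi_k$ is $2$-Lipschitz and moves points by at most $\ell_k/2$. Moreover,
\begin{equation}\label{coll}
\begin{gathered}
\Psi_k\text{ is constant on the disc of radius }\beta_j+1\\
\text{about each center of a stage }j<k.
\end{gathered}
\end{equation}
Indeed, $\Psi_j$ maps this disc into the concentric disc of radius $2\beta_j$, which $\phi_j$ collapses.

The centers of stage $k$ are treated one after another. For a center $c$, let $\mathcal I$ be the set of bonds of $\cA_k$ within distance $\ell_k$ of $c$. Make attempts with the radii
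\[
r=4^i\ell_k,\qquad i=1,\dots,q_k,\qquad q_k=\lfloor\tfrac14\log_4\ell_k\rfloor,
\]
stopping at the first success. Each attempt uses
\[
b(v)=\min\Big\{1,\ \max\big\{0,\ 2-\dist(\Psi_kv,c)/r\big\}\Big\}.
\]

Let us check (a) and (b). Clearly $|\partial b|\le2/r$. Also $b=1$ within distance $3r/4+1$ of $c$, and $b=0$ beyond distance $3r-1$, where $3r\le\beta_k$. The first region contains the faces adjacent to $\mathcal I$ and to the bonds frozen by the previous attempts at $c$. The second contains the faces adjacent to the other active bonds, because $c$ is isolated. It also contains the faces adjacent to the bonds frozen at the other centers of this stage. Every remaining frozen bond lies within $\beta_j$ of a center of a stage $j<k$, and there $\partial b=0$ by (\ref{coll}). So Lemma \ref{l:att} applies to every attempt.

\begin{lemma}\label{l:sparse}
For any bonds $z_1,\dots,z_a$ at mutual distances greater than $\ell_k$,
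\begin{equation}\label{sparse}
\PP\{z_1,\dots,z_a\in\cA_k\}\le\ell_k^{-30a}.
\end{equation}
\end{lemma}

\begin{proof}
For $k=0$ this is Lemma \ref{l:start}. Assume (\ref{sparse}) for $k$. If $z\in\cA_{k+1}$, then $z\in\cA_k$ and at least one of the following holds.
\begin{enumerate}
\item[1.] The bond $z$ is not isolated.
\item[2.] There is a center within $\ell_k$ of $z$, and all $q_k$ attempts there are tame failures.
\item[3.] For some bond $c$ within $\ell_k$ of $z$ and some $r=4^i\ell_k$, $1\le i\le q_k$, the initial values of $\xi$ satisfy
\[
\sum_{\dist(e,c)\le3r}d_e^{-3}>C_0r^2 .
\]
\end{enumerate}
Take bonds at mutual distances greater than $\ell_{k+1}$, and split them into three groups, of sizes $a_1,a_2,a_3$, according to these cases.

In case 1 each $z$ has a partner in $\cA_k$ at a distance in $(\ell_k,R_k]$. The resulting $2a_1$ bonds are more than $\ell_k$ apart. By a union bound over the partners, the probability for this group is at most $P_1^{a_1}$, where $P_1=C\ell_k^{3-60}$.

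In case 2 different bonds have different centers, and these are determined by the record at the beginning of the stage. Applying Lemma \ref{l:att} to the successive attempts, we get the bound $(5/Q)^{q_ka_2}$. Since $q_k\ge\frac18\log_4\ell_k$, this is at most $P_2^{a_2}$, where $P_2=\ell_{k+1}^{-400}$.

In case 3 the sum contains at most $100r^2$ i.i.d.\ terms with all moments finite, and its mean is at most $C_0r^2/2$. By Rosenthal's inequality it exceeds $C_0r^2$ with probability at most $C_pr^{-p}$ for every $p$. So for large $\ell_0$ case 3 has probability at most $P_2$ for each $z$. These events involve disjoint sets of variables $\xi_e$, which gives the bound $P_2^{a_3}$.

The smallest of the three bounds is at most $P_1^{0.8a_1}P_2^{0.1a_2}P_2^{0.1a_3}$. Summing over the splittings, we obtain $(P_1^{0.8}+2P_2^{0.1})^a$. For large $\ell_0$,
\[
P_1^{0.8}+2P_2^{0.1}\le C\ell_k^{-45.6}+2\ell_{k+1}^{-40}\le\ell_{k+1}^{-30}.\qedhere
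\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Let $\rho=\dist(x,y)$, so that $1\le\rho\le|x-y|\le2\rho$.

Suppose first that $\rho<\ell_0^2$. Take the unit current $k$ along a shortest path, with $\dv k=\delta_x-\delta_y=n^y-n^x$. By Lemma \ref{l:flat}, with probability at least $1-2\ell_0^2\varepsilon\ge1-\delta$ no bond of the path is rough. In that case the product in (\ref{shift}) is at least $(1-\varepsilon)^{2\ell_0^2}\ge1/2$. Now (\ref{xy}) and (\ref{shift}) give (\ref{main}).

Suppose next that $\rho\ge\ell_0^2$. Let $K$ be the largest integer with $\ell_K\le\sqrt\rho$; then $\ell_K>\rho^{1/3}$. Run the stages $0,\dots,K-1$, and put $\Psi=\Psi_K$. Let $\cG$ be the event that
\begin{itemize}
\item no bond of $\cA_K$ is within $2\rho$ of $x$, and
\item for each $j<K$, no bond of $\cA_j$ is within $R_j$ of $x$ or $y$.
\end{itemize}
It is determined by the record. By Lemma \ref{l:sparse},
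\begin{equation}\label{good}
\PP(\cG^c)\le C\rho^{2-10}+C\sum_j\ell_j^{3-30}\le\delta/4 .
\end{equation}

Write $\Delta(z)=\dist(z,\{x,y\})$. On $\cG$ the map $\phi_j$ fixes the points with $\Delta\le R_j/2$, so it moves any point $z$ by at most $\varepsilon_j\Delta(z)$. By (\ref{scales}),
\begin{equation}\label{disp}
\dist(\Psi z,z)\le\Delta(z)/2 .
\end{equation}
In particular, $\Psi$ is homotopic to the identity as a map of $\mathbb T\setminus\{x,y\}$.

We now construct a move that carries the vacancy from $x$ to $y$. The $\rho/10$-neighborhood of a shortest segment $[x,y]$ can be identified with a subset of $\mathbb C$. There take the principal branch of
\[
\frac1{2\pi}\arg\frac{z-y}{z-x},
\]
whose only discontinuity is a unit jump across the segment. Multiply it by a $C/\rho$-Lipschitz cutoff that equals $1$ within $\rho/20$ of the segment and $0$ beyond $\rho/10$. We obtain a continuous map $\vartheta:\mathbb T\setminus\{x,y\}\to\mathbb R/\mathbb Z$. It satisfies $|\nabla\vartheta|\le C/\Delta$ and has opposite unit winding numbers about $x$ and $y$.

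Put $\omega=\vartheta\circ\Psi$ on the faces. Let $-f_e$ be the continuous increment of $\vartheta\circ\Psi$ along the dual bond that crosses $e$ from right to left. Then $g=(f,\omega)$ is a move, determined by the record. The divergence of $f$ at a site is, up to a common sign, the winding number of $\vartheta\circ\Psi$ about this site. So, replacing $\vartheta$ by $-\vartheta$ if necessary and using (\ref{disp}), we have
\begin{equation}\label{f}
\dv f=\delta_x-\delta_y,\qquad|f_e|\le C/\Delta(e).
\end{equation}
Both $f$ and $\omega$ vanish beyond distance $3\rho/2$ from $x$, hence at the active bonds and the adjacent faces. By (\ref{coll}), $f$ also vanishes on all other frozen bonds. Thus $g$ and $g^{-1}$ are admissible on $\cG$. Set
\[
D_\pm=\prod_{e\notin\Phi}\frac{\zeta(\xi_e\pm f_e)}{\zeta(\xi_e)} .
\]

Since the procedure preserves $\occ$, the number $\cZ(n)$ is the mass of the set $\{\occ=n\}$ with respect to the density in (I). Take $n=n^x\pm(\delta_x-\delta_y)$, keep only the records in $\cG$, and substitute $g^{\pm1}Y$ for $Y$. By (\ref{occ}) and the invariance of $F$,
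\begin{equation}\label{key}
\cZ\big(n^x\pm(\delta_x-\delta_y)\big)\ge\cZ(n^x)\,\EE\{\mathbf 1_\cG D_\pm\mid\cE\}.
\end{equation}
With the lower sign, (\ref{key}) and (\ref{ward}) give $\EE\{\mathbf 1_\cG D_-\}\le1$. Hence
\begin{equation}\label{Dm}
\PP\big(\cG\cap\{D_->4/\delta\}\big)\le\delta/4 .
\end{equation}

Consider the initial values of $\xi$ on the bonds within $2\rho$ of $x$. By Markov's inequality, with probability at least $1-\delta/4$,
\[
\sum_e\Delta(e)^{-2}d_e^{-3}\le\frac{C\log\rho}\delta,\qquad\sum_e\Delta(e)^{-3}d_e^{-3}\le\frac C\delta .
\]
The second inequality and (\ref{f}) show that $|f_e|\le C\delta^{-1/3}d_e\le\sigma d_e/2$. Then the first inequality and (\ref{curv}) give, on $\cG$,
\begin{equation}\label{prod}
D_+D_-\ge\exp\{-C\sigma^{-2}\delta^{-1}\log\rho\}\ge\rho^{-\eta},
\end{equation}
provided that $\sigma$ is large.

By (\ref{good}), (\ref{Dm}) and (\ref{prod}), $\mathbf 1_\cG D_+\ge\frac\delta4\rho^{-\eta}$ with probability at least $1-\delta$. Finally, (\ref{xy}) and (\ref{key}) with the upper sign yield
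\[
\PP_y(A)\ge\EE\{\mathbf 1_A\mathbf 1_\cG D_+\}\ge\frac\delta4\,\rho^{-\eta}\big(\PP_x(A)-\delta\big).
\]
This proves (\ref{main}). \qed

\subsection{Proof of Theorem \ref{thm:1}}

The column $i_x$ of $G$ is annihilated by all rows of $X$ except $i_x$. So it equals $\psi/(X\psi)_{i_x}$. The row $i_x$ is independent of $\psi$, and therefore
\begin{equation}\label{Gpsi}
I_x(y)=\frac{S_y}{S_x|\lambda|^2},\qquad|G_{ji_x}|^2\le\frac1{J_{x[j]}|\lambda|^2},
\end{equation}
where $\lambda$ is a standard complex Gaussian variable independent of $\{|\psi_j|\}$.

\medskip
(i) Let $p=\PP_x\{S_y\ge S_x\}$. The reflection $z\mapsto x+y-z$ shows that $p=\PP_y\{S_x\ge S_y\}$. If $p\le1/2$, then $\PP_x\{S_x\ge S_y\}\ge1/2$, and (\ref{main}) with $\delta=1/4$ gives $p\ge|x-y|^{-\eta}/64$. So this bound holds in any case. By (\ref{Gpsi}),
\[
\PP\{I_x(y)\ge1\}\ge p\,\PP\{|\lambda|\le1\}=(1-e^{-1})p .
\]

(ii) Let $A_z$ be the event that $S_z>S_y$ for all $y$ with $R^{1-\eta}\le|y-z|\le R$. The number $\PP_z(A_z)$ does not depend on $z$, and by (\ref{Gpsi}) we must show that it is at most $\delta$. Suppose that it is not. Then (\ref{main}), applied with $\delta/2$, gives $\PP_0(A_z)\ge cR^{-\eta}$ for $|z|\le R/2$. Hence
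\[
\EE_0\sum_{|z|\le R/2}\mathbf 1_{A_z}\ge cR^{2-\eta}.
\]
But if $A_z$ and $A_{z'}$ both occur and $|z|,|z'|\le R/2$, then $|z-z'|<R^{1-\eta}$. So the sum never exceeds $CR^{2-2\eta}$, which is a contradiction for large $R$.

\medskip
(iii) Now let $A_z$ be the event that the ball of radius $L^{1-\eta}$ about $z$ carries at least $\delta$ of the norm $\sum|\psi_j|^2=1$. Then $\sum_z\mathbf 1_{A_z}\le CL^{2-2\eta}/\delta$. If $\PP_z(A_z)>\delta$, then, as above, the $\PP_0$-expectation of this sum is at least $cL^{2-\eta}$. This is impossible for large $L$.

\medskip
(iv) Assume (\ref{DL}), where we may take $\gamma\le1$. Constants may now depend on $W,\alpha,\varepsilon,\gamma$. Put $\ell=L^{\gamma/4}$ and $\mu=\frac14\log(1/\alpha)$, and write $d=|[u]-[v]|$. With probability tending to $1$ as $L\to\infty$, the following hold for all indices.
\begin{itemize}
\item The sum in (\ref{DL}) is at most $e^{-d^\gamma/2}$ whenever $d\ge\ell$. This follows from Markov's inequality.
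\item $|G_{ji}|^2\le L^3/J_{[i][j]}$. This follows from (\ref{Gpsi}), which is valid for every row.
\item $|X_{ij}|\le J_{[i][j]}^{1/2}\log L$. Consequently $\|H\|\le\Omega$ and $|(H^k)_{uv}|\le\Omega^ke^{-\mu d}$ for all $k$, where $\Omega=C\log L$.
\end{itemize}
For $d\ge\ell$ put $a=\lfloor\mu d\rfloor$ and consider the polynomial
\[
P(E)=E^{-1}\big(1-(1-E^2/\Omega^2)^a\big).
\]
Expanding it in powers of $E$, we get $|P(H)_{uv}|\le2^ae^{-\mu d}=o(1)$. On the spectrum of $H$ we have $|E^{-1}-P(E)|\le\|G\|$. For $\varepsilon\le|E|\le\Omega$ we have $|E^{-1}-P(E)|\le\varepsilon^{-1}e^{-a\varepsilon^2/\Omega^2}=o(1)$. Therefore
\begin{equation}\label{dec}
|(H^{-1})_{uv}|\le\|G\|\,e^{-d^\gamma/2}+o(1),\qquad d\ge\ell .
\end{equation}
The entries with $d<\ell$ are at most $e^{C\ell}$. Since $\|G\|\le N\max|G_{ji}|$ and $Ne^{-\ell^\gamma/2}\to0$, the bound (\ref{dec}) implies $\|G\|\le e^{C\ell}$. Substituting this back into (\ref{dec}), we see that $G_{ji}=o(1)$ uniformly in $|[i]-[j]|\ge\sqrt L/2$. Hence, uniformly in $|y-x|\ge\sqrt L$,
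\[
I_x(y)\le o(1)+Ne^{C\ell}\alpha^{\sqrt L/2}=o(1).
\]
On the other hand $I_x(x)=|\lambda|^{-2}$, whose law does not depend on $L$. This contradicts (ii) with $\delta=1/2$, $\eta=1/4$ and $R=L/2$. \qed

\section{Appendix}

\subsection{Localization for small $\alpha$}

The next statement is the standard fractional moment estimate of \cite{AM}; see \cite{PSSS} for Wegner's orbital models. We denote the $W\times W$ blocks of $X$ and $G$ by $X_{xy}$ and $G_{xy}$.

\begin{proposition}\label{p:loc}
If $2W^2\sum_{z\in\mathbb Z^2\setminus\{0\}}\alpha^{|z|/2}e^{|z|}\le1$, then $\EE\|G_{yx}\|\le2We^{-|x-y|}$ for all $L$, $x$, $y$.
\end{proposition}

\begin{proof}
For $V\subset\Lambda$ let $G^V$ be the inverse of the restriction of $X$ to $V$. We prove the bound for $G^V$ by induction on $|V|$.

By the Schur formula, $G^V_{xx}=(X_{xx}-B)^{-1}$, where $B$ does not depend on $X_{xx}$. The norm of a column of this inverse is the reciprocal of the distance from one row of $X_{xx}-B$ to the span of the others. Given everything except that row, the distance has the law of $|\lambda+\mathrm{const}|$, with $\lambda$ a standard complex Gaussian variable. Also $\EE|\lambda+\mathrm{const}|^{-1}\le\sqrt\pi$. So the average of $\|G^V_{xx}\|$ over $X_{xx}$ is at most $2W$. This settles the case $y=x$.

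For $y\ne x$ we have
\[
G^V_{yx}=-\sum_{z\in V\setminus\{x\}}G^{V\setminus\{x\}}_{yz}\,X_{zx}\,G^V_{xx}.
\]
Average first over $X_{xx}$. The two remaining factors are independent, and $\EE\|X_{zx}\|\le W\alpha^{|z-x|/2}$. By the induction hypothesis,
\[
\EE\|G^V_{yx}\|\le2W^2\sum_{z\ne x}\alpha^{|z-x|/2}\cdot2We^{-|y-z|}\le2We^{-|x-y|}.\qedhere
\]
\end{proof}

\end{document}
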